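# Groups of polynomial residual finiteness growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finitely generated linear groups have polynomial residual finiteness growth. We prove a converse: every finitely generated group of polynomial residual finiteness growth has a representation over a finite product of fields whose kernel is a union of virtually solvable normal subgroups. It follows that a hyperbolic group or a mapping class group is linear if and only if its residual finiteness growth is polynomial, and that groups of polynomial residual finiteness growth satisfy the Tits alternative. We also show that residual finiteness growth $o(n/\log n)$ forces virtual nilpotence. This is sharp up to logarithmic factors and completes the proof of a conjecture of Deré and Matthys.

## 1. Introduction

Let $G$ be a group with a finite symmetric generating set and word length $|\cdot|$. Following Bou-Rabee [3], let $\mathrm{RF}_G(n)$ be the least $N$ such that every nontrivial element of length at most $n$ has nontrivial image in some quotient of order at most $N$. We say that $\mathrm{RF}_G$ is *polynomial* if $\mathrm{RF}_G(n)=O(n^a)$ for some $a$. This implies that $G$ is residually finite. If $H\le G$ is finitely generated, then $\mathrm{RF}_H(n)\le \mathrm{RF}_G(cn)$ for some $c$. "Linear" means linear over a field.

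### Previous results

Two basic problems ask what an upper bound on $\mathrm{RF}_G$ implies about $G$.

**Polynomial bounds.** Bou-Rabee and McReynolds [6] proved that $\mathrm{RF}_G$ is polynomial for every finitely generated linear group. In [7] they proved converses for hyperbolic groups, for modified functions in which the finite target must be a general linear group or a simple group. Koberda and Pengitore [20] gave related criteria for malabelian groups and their automorphism groups, again with restricted targets. These results do not treat $\mathrm{RF}_G$ itself.

**Polylogarithmic bounds.** Deré and Matthys [12, Conjecture 1] conjectured that $G$ is virtually nilpotent if and only if $\mathrm{RF}_G\asymp\log^k$ for some $k\ge0$. Deré, Matthys and Vandeputte [14] proved the forward implication. The converse was known for linear groups [5] and when only solvable quotients are used [4]. A linear lower bound is known for residually finite virtually solvable minimax groups that are not virtually nilpotent [13].

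### New results

We treat both problems for arbitrary finitely generated groups and arbitrary finite quotients.

**Theorem A.** *For every $a\ge1$ there is an integer $D$ with the following property. If $G$ is finitely generated and $\mathrm{RF}_G(n)=O(n^a)$, then there are fields $\mathbb K_1,\dots,\mathbb K_s$ and a homomorphism*
$$\rho:G\to \mathrm{GL}_D(\mathbb K_1)\times\dots\times \mathrm{GL}_D(\mathbb K_s)$$
*such that every finite subset of $\ker\rho$ has virtually solvable normal closure in $G$.*

In general $\rho$ cannot be made injective (Proposition 7.2). For many groups, however, we obtain an exact characterization of linearity. A group is *malabelian* if $[A,B]\neq1$ for all nontrivial normal subgroups $A,B$.

**Corollary B.** *Let $G$ be finitely generated.*

1. *If $G$ has no nontrivial finite or abelian normal subgroup, then $\mathrm{RF}_G$ is polynomial if and only if $G$ embeds in a finite product of linear groups.*
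2. *If $G$ is malabelian, hyperbolic or acylindrically hyperbolic, then $\mathrm{RF}_G$ is polynomial if and only if $G$ is linear. This applies to mapping class groups of closed orientable surfaces.*
3. *The residual finiteness growth of $\mathrm{Aut}(F_n)$ for $n\ge3$, and of $\mathrm{Out}(F_n)$ for $n\ge4$, is not polynomial.*

**Corollary C.** *A finitely generated group of polynomial residual finiteness growth is virtually solvable or contains a nonabelian free subgroup. In particular, it is neither an infinite torsion group nor a group of intermediate word growth.*

**Theorem D.** *If $G$ is finitely generated and $\mathrm{RF}_G(n)=o(n/\log n)$, then $G$ is virtually nilpotent.*

Together with [14], this proves the Deré–Matthys conjecture. It also shows that the only growth types that are $o(n/\log n)$ are the integer powers of $\log n$. The threshold is sharp up to logarithmic factors, because $\mathrm{RF}_{\mathbb Z\wr\mathbb Z}(n)=O(n\log^3n)$ (Proposition 7.1).

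### Method

We study *prime* quotients: finite quotients with a unique minimal normal subgroup, which is nonabelian. A large prime quotient either has a faithful representation of bounded degree, or contains a specified coset on which all element orders are small (Section 3). When $\mathrm{RF}_G$ is polynomial, a descent from larger to smaller prime quotients improves "small" to "bounded" (Section 4). The solution of the restricted Burnside problem then leaves only finitely many exceptional quotients.

The use of iterated commutators as common multiples, and of element orders to detect rank, comes from [5, 7]. The use of derived words to discard solvable normal subgroups comes from work on short laws [8, 25]. Here the commutators are chosen inside prime quotients, so no freeness or malabelian hypothesis on $G$ is needed. The proof depends on the classification of finite simple groups.

**Conventions.** Logarithms are to base 2, and $G$ is always finitely generated. A finite quotient is an epimorphism $\pi:G\to Q$ onto a finite group. Quotients with the same kernel are identified, so there are finitely many of each order. An element or subgroup *survives* in a quotient if its image is nontrivial. We write $K^{(j)}$ for the $j$-th derived subgroup of $K$.

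## 2. Tame normal subgroups

Lemmas 2.1 and 2.2(b) are versions of an argument of Milnor, in the form used by Eberhard, Maini, Sabatini and Tracey [15, §3].

**Lemma 2.1.** *Let $\pi:G\to Q$ be a finite quotient and $Y\subseteq G$. The normal closure of $\pi(Y)$ is generated by the elements $\pi(y^g)$ with $y\in Y$ and $|g|\le\log|Q|$.*

*Proof.* Let $H_i$ be generated by the $\pi(y^g)$ with $|g|\le i$. This is an increasing chain, so $H_i=H_{i+1}$ for some $i\le\log|Q|$. That $H_i$ is normal. ∎

For $K\trianglelefteq G$, let $\ell(K,\pi)$ be the least $L\ge0$ such that $\pi(K)$ is generated by images of elements of $K$ of length at most $L$. Lengths are measured in $G$. Call $K$ *tame* if there is $c$ such that $\ell(K,\pi)\le c\log|Q|$ for every finite quotient $\pi:G\to Q$.

**Lemma 2.2.**

(a) *The normal closure of a finite set is tame.*

(b) *We have $\ell(K^{(j)},\pi)\le4^j(\ell(K,\pi)+\log|Q|)$. In particular, if $K$ is tame, so is $K^{(j)}$.*

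(c) *If $K$ is tame and $G_1\trianglelefteq G$ has finite index, then $K\cap G_1$ is tame.*

*Proof.* Part (a) follows from Lemma 2.1.

For (b), the group $\pi(K')$ is the normal closure in $Q$ of the commutators of generators of $\pi(K)$. Thus $\ell(K',\pi)\le4\ell(K,\pi)+2\log|Q|$, and we iterate.

For (c), put $m=[G:G_1]$, and let $\tilde\pi$ be the quotient with kernel $\ker\pi\cap G_1$. It has order at most $m|Q|$. The subgroup $\tilde\pi(K\cap G_1)$ has index at most $m$ in $\tilde\pi(K)$. By Schreier's lemma, it is generated by images of elements of $K$ of length at most $2m\,\ell(K,\tilde\pi)$. These elements lie in $G_1$, since $\ker\tilde\pi\le G_1$. Hence $\ell(K\cap G_1,\pi)\le 2mc\log(m|Q|)$. ∎

We use the following theorem of Glasby [17].

**(G)** A solvable group of order at most $N$, where $N\ge2$, has derived length at most $3\log\log N+9$.

**Lemma 2.3.** *Suppose that $\mathrm{RF}_G$ is polynomial. If a tame normal subgroup $K$ has solvable image in every finite quotient of $G$, then $K$ is solvable.*

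*Proof.* Suppose $K^{(j)}\ne1$, and let $Q$ be a smallest quotient in which it survives. By Lemma 2.2(b), $K^{(j)}$ contains a nontrivial element of length $O(4^j\log|Q|)$. By (G), this length is $O(\log^7|Q|)$. The element survives in no smaller quotient, so
$$|Q|\le \mathrm{RF}_G(c\log^7|Q|)$$
with $c$ independent of $j$. This bounds $|Q|$, and hence $j$. ∎

## 3. Prime quotients

Call a finite group $P$ *prime* if it has a unique minimal normal subgroup and this subgroup is nonabelian. Then
$$T^k\le P\le \mathrm{Aut}(T)\wr S_k$$
for a nonabelian simple group $T$, and $P$ permutes the $k$ factors transitively. We keep this notation throughout. Two elementary facts will be used.

**(P1)** Every nontrivial normal subgroup of $P$ contains $T^k$ and has trivial centralizer.

**(P2)** Every nonsolvable normal subgroup of a finite group $Q$ survives in a prime quotient of $Q$.

For (P2), take a nonabelian chief factor $V$ of $Q$ within that subgroup and use $Q/C_Q(V)$.

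### 3.1. Facts about simple groups

Write $\mathrm{mo}(H)$ for the largest order of an element of a finite group $H$. We use the classification and the following standard facts; see [11] and [18, Chapter 2, especially §2.5].

**(S1)** We have $|\mathrm{Aut}(T)|\le|T|^2$. The group $\mathrm{Out}(T)$ has order $O(\log|T|)$ and is solvable of derived length at most 3.

**(S2)** We have $\mathrm{mo}(\mathrm{Aut}(T))=|T|^{o(1)}$ as the alternating degree or the Lie rank of $T$ tends to infinity.

For alternating groups this follows from Landau's estimate $\log \mathrm{mo}(S_n)=O(\sqrt{n\log n})$. If $T$ is classical with natural module $F^n$ and $n>8$, then a subgroup of index at most 2 in $\mathrm{Aut}(T)$ lies in $\mathrm{P\Gamma L}_n(F)$. So $\mathrm{mo}(\mathrm{Aut}(T))\le2|F|^n\log|F|$, whereas $|T|\ge|F|^{cn^2}$ for an absolute $c>0$.

**(S3)** Let $T$ be a sufficiently large simple group of Lie type, of untwisted rank at most $r$. There are a finite field $F$ with $|F|\le|T|$, an integer $m\le4r^2$, and normal subgroups $T\le I\le A$ of $\mathrm{Aut}(T)$ such that:

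- $[\mathrm{Aut}(T):A]\le6$;
- $I\le \mathrm{GL}_m(F)$ and $A=I\rtimes \mathrm{Aut}(F)$, where $\mathrm{Aut}(F)$ acts on matrix entries;
- every coset of $T$ in $I$ contains a diagonal matrix;
- $T$ contains a cyclic group $U$ of diagonal matrices of order $|F_1|-1$ or $(|F_1|-1)/2$, where $F_1$ is a subfield with $[F:F_1]\le3$.

Here $I$ is the group of inner-diagonal automorphisms, written in a Chevalley basis of the Lie algebra. For Chevalley and Steinberg groups one can take $U=\{h_\beta(\lambda):\lambda\in F_1^\times\}$, where $\beta$ is the highest root and $F_1$ is the field fixed by the twist. For Suzuki and Ree groups, $F_1=F$ and the Cartan subgroup is a product of copies of $F^\times$.

### 3.2. Diameters and element orders

Let $\mathrm{diam}(H)$ be the largest diameter of a connected Cayley graph of a finite group $H$. We use three known bounds.

- If $H\le S_k$, then $\mathrm{diam}(H)\le\exp(O(\sqrt{k\log k}))$ [2, Theorem 1.3].
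- $\mathrm{diam}(T^k)\le20k^3\,\mathrm{diam}(T)^2$ [2, Lemma 5.4].
- $\mathrm{diam}(T)=O_\varepsilon(|T|^\varepsilon)$ for every $\varepsilon>0$ [10]. This also follows by combining the stronger bounds in [1, 9, 19, 22].

**Lemma 3.1.** *If $P$ is prime and $S\trianglelefteq P$, then $\mathrm{diam}(S)\le|P|^{o(1)}$, uniformly as $|P|\to\infty$.*

*Proof.* By Schreier's lemma, the function $2\,\mathrm{diam}+1$ is submultiplicative in group extensions. Assume $S\neq1$, and put $B=S\cap \mathrm{Aut}(T)^k$, so that $T^k\le B$.

Since $k\le\log|P|$, the quoted bounds show that $S/B$ and $T^k$ have diameter at most $|P|^{o(1)}$. By (S1), $B/T^k$ has a normal series with three abelian factors, each of exponent $O(\log|P|)$. An abelian group $H$ of exponent $e$ has diameter at most $e\log|H|$. Multiplying these five bounds proves the lemma. ∎

**Lemma 3.2.** *For every $\delta>0$ there is an integer $r$ with the following property. If $P$ is prime, $|P|>r$ and $\mathrm{mo}(P)>|P|^\delta$, then $k\le r$ and $T$ is a group of Lie type of rank at most $r$ satisfying (S3).*

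*Proof.* By (S1), $\mathrm{mo}(P)\le \mathrm{mo}(S_k)|T|^2=e^{o(k)}|T|^2$. Since $|P|\ge|T|^k$, this bounds $k$ in terms of $\delta$. Now $|P|\le k!\,|T|^{2k}$, so $T$ is large when $P$ is large. Finally, $\mathrm{mo}(P)\le k!\,\mathrm{mo}(\mathrm{Aut}(T))^k$, and (S2) and the classification finish the proof. ∎

These groups need not have faithful representations of bounded degree, because they can involve field automorphisms of large order. We detect such automorphisms by looking at cosets. For $K\trianglelefteq G$, a finite nonempty set $X\subseteq G$ and a finite quotient $\pi$, define
$$\mu_{X,K}(\pi)=\min_{x\in X}\ \max_{g\in xK}\ \mathrm{ord}\,\pi(g).$$
Note that $\mu_{X,K}(\pi)\le\mu_{\{1\},G}(\pi)=\mathrm{mo}(\pi(G))$.

**Proposition 3.3.** *For every $\delta>0$ there is an integer $D$ with the following property. Every finitely generated group $G$ has a tame normal subgroup $K$ and a finite nonempty subset $X$ such that $\mu=\mu_{X,K}$ satisfies:*

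(a) *For all but finitely many prime quotients $\pi:G\to P$ with $\mu(\pi)>|P|^\delta$, the group $P$ embeds in $\mathrm{GL}_D(F)$ for some finite field $F$.*

(b) *For every $M$, only finitely many prime quotients satisfy both $\mathrm{mo}(P)>|P|^\delta$ and $\mu(\pi)\le M$.*

*Proof.* Take $r$ from Lemma 3.2 and put
$$J=6^r\,r!,\qquad s=\lceil2(4r^2+1)/\delta\rceil,\qquad E=s!.$$
Let $G_0$ be the intersection of all subgroups of index at most $J$ in $G$. It is normal and of finite index, so it has a finite generating set $y_1,\dots,y_b$. Put $K=G_0'$, which is tame by Lemma 2.2. Choose an integer $L$ with $r(L+2r)^b<(r+1)L^b$, and put
$$X=\{y_1^{e_1}\cdots y_b^{e_b}:0\le e_i<L\}.$$

*Claim.* Given at most $r$ homomorphisms from $G_0$ to abelian groups, each with image of order greater than $r$, some $x\in X$ lies in none of their kernels.

Indeed, the exponent vectors killed by one such homomorphism form a subgroup $\Lambda\le\mathbb Z^b$ of index greater than $r$. It has $r+1$ distinct cosets with representatives of $\ell^1$-norm at most $r$. The corresponding translates of $\Lambda\cap[0,L)^b$ are disjoint and lie in a box with $(L+2r)^b$ points. So $|\Lambda\cap[0,L)^b|<L^b/r$, which proves the claim.

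Both (a) and (b) concern quotients with $\mathrm{mo}(P)>|P|^\delta$. After discarding finitely many, we may assume that $k\le r$ and use the notation of (S3). Put $q=|F|$. Since $|P|$ is bounded in terms of $q$ and $r$, we may also assume that $q$ is as large as we wish.

The subgroup $P_1=P\cap A^k$ has index at most $J$ in $P$, so $\pi(G_0)\le P_1$. Let $\chi_i:P_1\to \mathrm{Aut}(F)$ record the field automorphism in coordinate $i$. The subgroup $\pi(G_0)$ is normal in $P$, and $P$ is transitive on coordinates. Hence the cyclic groups $\chi_i(\pi(G_0))$ all have the same order $\nu$.

**Proof of (a).** Suppose first that $\nu>rE$. Apply the claim to the homomorphisms $g\mapsto\chi_i(\pi(g))^E$. We obtain $x\in X$ such that $\chi_i(\pi(g))$ has order greater than $s$ for all $g\in xK$ and all $i$.

Let $\alpha=h\varphi$ be a coordinate of such a $\pi(g)$, where $h\in I$ and $\varphi\in \mathrm{Aut}(F)$ has order $t>s$. We use the observation underlying Shintani descent. The matrix $\alpha^t\in \mathrm{GL}_m(F)$ commutes with $h\varphi$, so it is conjugate to its image under $\varphi$. Its characteristic polynomial therefore has coefficients in the fixed field of $\varphi$, which has order $q_0=q^{1/t}$.

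It follows that the semisimple part of $\alpha^t$ has order at most $q_0^m$. Its unipotent part has order at most $m\cdot\mathrm{char}\,F\le mq_0$. For large $q$ this gives
$$\mathrm{ord}\,\alpha\le tm\,q^{(m+1)/s}\le4r^2(\log q)\,q^{\delta/2}\le|T|^\delta.$$
Multiplying over the coordinates gives $\mu(\pi)\le|T|^{k\delta}\le|P|^\delta$.

Under the hypothesis of (a), we therefore have $\nu\le rE$. Every $J!$-th power in $G$ lies in $G_0$, so each cyclic group $\chi_i(P_1)$ has order at most $J!\,rE$. Hence $P\cap I^k\le \mathrm{GL}_{mk}(F)$ has index at most $J(J!\,rE)^r$ in $P$. Inducing this representation gives a faithful representation of $P$ of degree at most
$$D=4r^3J(J!\,rE)^r.$$

**Proof of (b).** If $|P|>[G:G_0]$, then $\pi(G_0)$ is nontrivial and contains the perfect group $T^k$. Hence $\pi(K)\supseteq T^k$.

Suppose that $\mu(\pi)\le M$. Projecting to the first coordinate gives a coset of $T$ in $A$ all of whose elements have order at most $M$. By (S3), this coset contains an element $\beta=h\varphi$ with $h$ diagonal. The order of $\varphi$ is at most $M$, so its fixed field in $F_1$ has at least $q^{1/(3M)}$ elements.

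The automorphism $\varphi$ acts on $F_1^\times$ and on $U$ by the same power map. It therefore fixes an element $u\in U$ of order at least $(q^{1/(3M)}-1)/2$. This element commutes with $\beta$. Both $\beta$ and $u\beta$ have order at most $M$, so $\mathrm{ord}\,u\le M^2$. This bounds $q$, and hence $|P|$. ∎

## 4. Descent and the proof of Theorem A

In this section $\mathrm{RF}_G(n)\le Cn^a$ with $a\ge1$. Put
$$\eta=\frac1{5a},\qquad\delta=\frac\eta3.$$

**Lemma 4.1 (Descent).** *Let $\pi:G\to P$ be a prime quotient of sufficiently large order $N$. Suppose that $1\le t\le N^\eta$, and that $y_1,\dots,y_t\in G$ have length at most $N^\eta$ and all survive in $P$. Then there is a single prime quotient of order less than $N$ in which they all survive.*

*Proof.* Suppose that $u$ and $v$ survive in $P$. By (P1), $\pi(u)$ does not centralize the normal closure of $\pi(v)$. By Lemma 2.1, there is $g$ with $|g|\le\log N$ such that $[u,v^g]$ survives in $P$. If $|u|,|v|\le L$, then
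$$|[u,v^g]|+2\log N\le4(L+2\log N).\tag{1}$$

Repeat entries of the list $y_1,\dots,y_t$ until it has $2^i\le2t$ entries. Combine the entries in pairs by the operation above, and continue for $i$ rounds. The result is an element $w$ that survives in $P$ and lies in the normal closure of each of $y_1,\dots,y_t$. Let $W$ be the normal closure of $w$ in $G$.

Put $w_0=w$, and use the same operation to choose elements $w_{j+1}=[w_j,w_j^{g_j}]$ surviving in $P$. Then $w_j\in W^{(j)}$. For $d=\lceil3\log\log N+9\rceil$ and large $N$, inequality (1) gives
$$|w_d|\le4^{i+d}(N^\eta+2\log N)=O(N^{3\eta}\log^6N),$$
so $|w_d|\le N^{4\eta}$.

Since $w_d\neq1$, it survives in a quotient $Q$ of order at most $CN^{4/5}<N$. The image of $W$ in $Q$ has nontrivial $d$-th derived subgroup, so it is nonsolvable by (G). By (P2), $W$ survives in a prime quotient of $Q$. Then $w$ survives there, and hence so does each of $y_1,\dots,y_t$. ∎

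For $Z\trianglelefteq G$, let $\mathcal P(Z)$ be the set of prime quotients of $G$ in which $Z$ survives.

**Lemma 4.2.** *Let $Z$ and $K$ be tame normal subgroups, let $X$ be finite and nonempty, and put $\mu=\mu_{X,K}$. Suppose that $\mu(\pi)\le|\pi(G)|^\delta$ for all but finitely many $\pi\in\mathcal P(Z)$. Then $\mu$ is bounded on $\mathcal P(Z)$.*

*Proof.* Suppose not. Take a large integer $M$, and choose $\pi\in\mathcal P(Z)$ with $\mu(\pi)>M$ and $N=|\pi(G)|$ as small as possible. Since $N>M$, we may assume that $N$ is large and that $\pi$ is not one of the exceptions. Thus $M<N^\delta$.

Since $Z$ is tame, some $z\in Z$ of length $O(\log N)$ survives under $\pi$.

Every element of $\pi(K)$ is the image of an element of $K$ of length at most $\mathrm{diam}(\pi(K))\,\ell(K,\pi)$. By Lemma 3.1 and tameness, this is at most $N^{o(1)}$. So for each $x\in X$ we can choose $g_x\in xK$ with
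$$|g_x|\le N^\delta,\qquad \mathrm{ord}\,\pi(g_x)>M.$$

Consider $z$ together with the powers $g_x^j$ for $x\in X$ and $1\le j\le M$. These elements all survive under $\pi$. There are at most $1+|X|N^\delta\le N^\eta$ of them, and each has length at most $N^{2\delta}\le N^\eta$. By Lemma 4.1, they all survive in a smaller prime quotient $\pi'$. Then $\pi'\in\mathcal P(Z)$ and $\mu(\pi')>M$, contradicting minimality. ∎

Let $D$ be given by Proposition 3.3 for our $\delta$. It depends only on $a$. Let $R$ be the intersection of the kernels of all homomorphisms $G\to \mathrm{GL}_D(F)$, where $F$ ranges over finite fields.

**Theorem 4.3.** *Every tame normal subgroup $Z$ of $G$ contained in $R$ is virtually solvable.*

*Proof.* Let $\mu$ be as in Proposition 3.3. Since $Z\le R$, no quotient in $\mathcal P(Z)$ embeds in $\mathrm{GL}_D(F)$ for a finite field $F$. By Proposition 3.3(a) and Lemma 4.2, $\mu$ is bounded on $\mathcal P(Z)$.

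By Proposition 3.3(b), all but finitely many quotients $P$ in $\mathcal P(Z)$ now satisfy $\mathrm{mo}(P)\le|P|^\delta$. Apply Lemma 4.2 again, with $K=G$ and $X=\{1\}$. It shows that the groups in $\mathcal P(Z)$ have bounded exponent.

By the solution of the restricted Burnside problem [27], finite groups of bounded exponent with a bounded number of generators have bounded order. So $\mathcal P(Z)$ is finite.

Let $G_1$ be the intersection of the kernels of its members, with $G_1=G$ if there are none. Then $Z\cap G_1$ has finite index in $Z$ and is tame by Lemma 2.2(c). It survives in no prime quotient of $G$, so by (P2) it has solvable image in every finite quotient. By Lemma 2.3, it is solvable. ∎

*Proof of Theorem A.* The group $G/R$ embeds in $\mathrm{GL}_D$ over a product of finite fields. The matrix entries of the generators generate a finitely generated reduced commutative ring. Such a ring has finitely many minimal primes, with zero intersection, so it embeds in a finite product of fields. This gives $\rho=(\rho_1,\dots,\rho_s)$ with kernel $R$.

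The normal closure of a finite subset of $R$ is tame, and hence virtually solvable by Theorem 4.3. ∎

## 5. Linearity and the Tits alternative

*Proof of Corollary B.* The "if" directions follow from [6], applied to each linear factor. For the converses, suppose that $\mathrm{RF}_G$ is polynomial, and take $\rho$ and $R$ as above.

(1) A nontrivial virtually solvable group has a nontrivial characteristic subgroup that is finite or abelian. Hence $R=1$.

(2) Finite and virtually cyclic groups are linear, and all other hyperbolic groups are acylindrically hyperbolic.

Suppose that $G$ is infinite and malabelian. It has no nontrivial abelian normal subgroup. It has no nontrivial finite normal subgroup either, since the centralizer would have finite index. So $R=1$. Nontrivial normal subgroups of $G$ intersect nontrivially, so some $\rho_i$ is injective.

Suppose that $G$ is acylindrically hyperbolic. We use three facts from [21, Corollary 1.5 and §7]: amenable normal subgroups of $G$ are finite; infinite normal subgroups of $G$ are acylindrically hyperbolic; and no acylindrically hyperbolic group is a direct product of two infinite groups.

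The group $R$ is locally virtually solvable, hence amenable, hence finite. Moreover, any two infinite normal subgroups $A,B$ have infinite intersection. Otherwise residual finiteness gives a finite-index normal subgroup $G_1$ meeting $A\cap B$ trivially, and the normal subgroup $(A\cap G_1)\times(B\cap G_1)$ contradicts the facts above.

Hence some $\ker\rho_i$ is finite. Choose a finite quotient that is injective on this kernel. The direct sum of its regular representation with $\rho_i$ is faithful.

(3) Every nontrivial normal subgroup of $\mathrm{Aut}(F_n)$ meets $\mathrm{Inn}(F_n)\cong F_n$ nontrivially, because $\mathrm{Inn}(F_n)$ has trivial centralizer. Since $F_n$ is malabelian, so is $\mathrm{Aut}(F_n)$. It is not linear for $n\ge3$ [16], so (2) applies. Finally, $\mathrm{Aut}(F_{n-1})$ embeds in $\mathrm{Out}(F_n)$. ∎

*Proof of Corollary C.* Suppose that $G$ has no nonabelian free subgroup. Then neither does any $\rho_i(G)$, so each is virtually solvable by Tits' theorem [26]. Thus $G_1^{(j)}\le R$ for some $j$ and some finite-index normal subgroup $G_1$.

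The group $Z=G_1^{(j)}$ is tame by Lemma 2.2, so it is virtually solvable by Theorem 4.3. Let $S$ be its largest solvable normal subgroup. The centralizer $H$ in $G_1$ of the finite group $Z/S$ has finite index in $G$ and satisfies $H^{(j+1)}\le S$. So $H$ is solvable.

For the last assertion, finitely generated solvable torsion groups are finite, and virtually solvable groups have polynomial or exponential word growth by the Milnor–Wolf theorem. ∎

## 6. The gap theorem

Bounds on $\mathrm{RF}_G$ do not pass to arbitrary quotients. They do pass to the following ones.

**Lemma 6.1.** *Suppose that $\mathrm{RF}_G$ is polynomial and $K\trianglelefteq G$ is tame. Then $\mathrm{RF}_{G/C_G(K)}(n)\le \mathrm{RF}_G(cn)$ for some constant $c$.*

*Proof.* Let $g\notin C_G(K)$ have length at most $n$. Choose a smallest finite quotient $\pi:G\to Q$ in which $\pi(g)$ does not centralize $\pi(K)$. By tameness, $\pi([g,y])\ne1$ for some $y\in K$ with $|y|\le c_0\log|Q|$. Minimality gives
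$$|Q|\le \mathrm{RF}_G(2n+2c_0\log|Q|).$$
If $\log|Q|\ge n$, this inequality bounds $|Q|$ by a constant. Hence $\log|Q|=O(n)$ in all cases, and $|Q|\le \mathrm{RF}_G(cn)$. Finally, $g$ survives in $Q/C_Q(\pi(K))$, which is a quotient of $G/C_G(K)$. ∎

**Lemma 6.2.** *Let $G$ be solvable and not virtually nilpotent. Suppose that it has an abelian normal subgroup $B$ with $G/B$ virtually nilpotent. Then $\mathrm{RF}_G(n)\ge cn/\log n$ for some $c>0$ and all large $n$.*

*Proof.* By Rosenblatt's theorem [23], a finitely generated solvable group that is not virtually nilpotent contains a free subsemigroup on two generators. Since $G/B$ has polynomial word growth, two distinct positive words of the same length in these generators agree modulo $B$. Write them as $t$ and $bt$, with $b\in B$. They also generate a free semigroup. Hence the $2^L$ elements
$$w_\epsilon=(b^{\epsilon_0}t)\cdots(b^{\epsilon_{L-1}}t)=\Big(\prod_{i=0}^{L-1}(t^ibt^{-i})^{\epsilon_i}\Big)t^L,\qquad\epsilon\in\{0,1\}^L,$$
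are distinct. They have length $O(L)$.

Let $\pi:G\to Q$ be a quotient of order at most $N$, and let $m$ be the size of the orbit of $\pi(b)$ under conjugation by $\langle\pi(t)\rangle$. Then $m\le|\pi(B)|$. Also $m\le[Q:\pi(B)]$, since $\pi(B)$ centralizes $\pi(b)$. So $m\le\sqrt N$.

The images of $w_\epsilon$ in all quotients of order at most $N$ are therefore determined by the integers
$$\sum_{i\equiv j\ (\mathrm{mod}\ m)}\epsilon_i\qquad(0\le j<m\le\sqrt N).$$
There are at most $N$ of these integers, each between $0$ and $L$. Take $L=\lceil2N\log N\rceil$. For large $N$ we have $(L+1)^N<2^L$, so two different sequences $\epsilon,\epsilon'$ give the same integers. Then $w_\epsilon w_{\epsilon'}^{-1}$ is nontrivial, has length $O(N\log N)$, and survives in no quotient of order at most $N$. ∎

The next statement implies Theorem D.

**Theorem 6.3.** *If $\mathrm{RF}_G$ is polynomial and $G$ is not virtually nilpotent, then $\mathrm{RF}_G(n)\ge cn/\log n$ for some $c>0$ and all large $n$.*

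*Proof.* Bradford and Thom [8] proved that $\mathrm{RF}_{F_2}(n)\ge cn^{3/2}/\log^5n$ for large $n$. This settles the case where $G$ contains $F_2$. Otherwise, by Corollary C, we may pass to a finite-index subgroup and assume that $G$ is solvable.

We use induction on the derived length $d$. The case $d\le1$ is vacuous. Put $A=G^{(d-1)}$ and $C_1=C_G(A)$. The subgroup $A$ is abelian and tame, and $G/C_1$ has derived length less than $d$. If $G/C_1$ is not virtually nilpotent, then Lemma 6.1 and induction finish the proof.

Otherwise $G/C_1$ is finitely presented. So $C_1$ is the normal closure of a finite set, and is tame. Put $C_2=C_G(C_1)$. Since $A\le C_2$, the group $G/C_2$ also has derived length less than $d$. As before, we are done unless $G/C_2$ is virtually nilpotent.

In the remaining case, $B=C_1\cap C_2$ is the centre of $C_1$, and $G/B$ embeds in the virtually nilpotent group $G/C_1\times G/C_2$. Lemma 6.2 applies. ∎

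## 7. Sharpness

**Proposition 7.1.** $\mathrm{RF}_{\mathbb Z\wr\mathbb Z}(n)=O(n\log^3n)$.

*Proof.* Write $\mathbb Z\wr\mathbb Z=\mathbb Z[x^{\pm1}]\rtimes\langle x\rangle$, with the standard generators. An element of length at most $n$ outside the base group survives in $\mathbb Z/(n+1)$. A nontrivial element of length at most $n$ in the base group is conjugate to a nonzero polynomial $f$ of degree at most $n$, whose coefficients have absolute values summing to at most $n$.

Let $n$ be large, and put $M=\lceil\sqrt n\log n\rceil$ and $J=\lceil4\log M\rceil$. By the Siegel–Walfisz theorem [24], for each $1\le j\le J$ there are at least $M/(2\log M)$ integers $m\in(M,2M]$ such that $jm+1$ is prime. This gives at least $2M$ pairs $(j,m)$. So at least $M/J$ values of $m$ occur in two or more pairs.

The degrees of the corresponding cyclotomic polynomials sum to at least $cM^2/(J\log\log M)$, which exceeds $n$. Hence for one such $m$ we have $f(\zeta)\ne0$, where $\zeta$ is a primitive $m$-th root of unity. Let $p,p'\equiv1\pmod m$ be two of the associated primes.

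The norm of $f(\zeta)$ is nonzero and has absolute value at most $n^{\phi(m)}$. Since $pp'>M^2>n$, the number $f(\zeta)$ is not divisible by $pp'$ in $\mathbb Z[\zeta]$. Both primes split completely. So $f(\zeta)$ is nonzero modulo a prime ideal above one of them, say $p$.

We obtain $\lambda\in\mathbb F_p^\times$ of order $m$ with $f(\lambda)\ne0$. Thus $f$ survives in $\mathbb F_p\rtimes\langle\lambda\rangle$, which has order $pm=O(JM^2)=O(n\log^3n)$. ∎

The next example, a variant of P. Hall's centre-by-metabelian groups, shows that the kernel in Theorem A is needed.

**Proposition 7.2.** *There is a finitely generated solvable group of polynomial residual finiteness growth that embeds in no finite product of linear groups.*

*Proof.* Let $\Lambda=\mathbb F_2[x^{\pm1}]$. Let $H\le \mathrm{GL}_3(\Lambda)$ be generated by
$$u=1+E_{12},\qquad v=1+E_{23},\qquad t=\mathrm{diag}(1,x,1).$$
The elements $c_k=[t^{-k}ut^k,v]=1+x^kE_{13}$, for $k\in\mathbb Z$, generate a central subgroup, which we identify with $\Lambda$. Put $B=\{w^2+w:w\in\Lambda\}$ and $G=H/B$. The monomials $x^k$ with $k$ odd or zero form a basis of $\Lambda/B$. In $G$ we therefore have $c_{2k}=c_k$ for all $k$, and $c_k\ne c_0$ for $k\ne0$.

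*The function $\mathrm{RF}_G$ is polynomial.* The group $H/\Lambda$ is linear, through the upper left and lower right $2\times2$ blocks. By [6], it remains to detect nontrivial elements of $\Lambda/B$ of length at most $n$. Such an element is represented by a nonempty sum $w$ of distinct monomials $x^k$, with $|k|\le n$ and $k$ odd or zero.

Choose $q=2^m$ with $m$ odd, $q>16n^2$ and $q=O(n^2)$. The residues $k2^i$ modulo $q-1$, for odd $|k|\le n$ and $0\le i<m$, are nonzero and distinct. Indeed, after multiplying by a power of 2 and possibly swapping sides, a coincidence becomes $k2^j\equiv k'$ with $0\le j\le m/2$. Both sides have absolute value less than $q/4$, so they are equal, which forces $j=0$ and $k=k'$.

Since also $\mathrm{Tr}_{\mathbb F_q/\mathbb F_2}(1)=1$, the function $\lambda\mapsto \mathrm{Tr}_{\mathbb F_q/\mathbb F_2}\,w(\lambda)$ is a nonempty sum of distinct characters $\mathbb F_q^\times\to\mathbb F_q^\times$. It is therefore nonzero at some $\lambda$. Substitute $x=\lambda$ and factor out the central matrices $1+yE_{13}$ with $\mathrm{Tr}\,y=0$. This kills $B$ and detects $w$ in a group of order at most $2q^3$.

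*The group $G$ does not embed.* Let $\sigma$ be a finite-dimensional representation of $G$ over an algebraically closed field. Choose $e\ge1$ such that the eigenvalues of $\sigma(t)^e$ generate a torsion-free group $\Gamma$. In positive characteristic, also arrange that $\sigma(t)^e$ is diagonalizable.

As a function of $j\in\mathbb Z$, each entry of $\sigma(c_{ej})$ has a unique expression as a finite sum $\sum_{\gamma\in\Gamma}f_\gamma(j)\gamma^j$. Here the $f_\gamma$ are polynomials, taken to be constant in positive characteristic. This function is unchanged by $j\mapsto2j$. Squaring is injective on $\Gamma$, so the finite set $\{\gamma:f_\gamma\neq0\}$ is closed under squaring. It is therefore contained in $\{1\}$. The identity $f_1(2j)=f_1(j)$ then makes $f_1$ constant.

Thus $\sigma(c_{ej})=\sigma(c_0)$ for all $j$. Given finitely many representations, take a positive common multiple $k$ of their values of $e$. All of them kill the nontrivial element $c_kc_0^{-1}$. ∎
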